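\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bp}{\bar{\partial}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\hL}{\widehat{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Hermitian harmonic maps into CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{2020 Mathematics Subject Classification:} 58E20; 53C55; 32J18; 20E08.}

\begin{abstract}
We construct Hermitian harmonic maps into arbitrary complete CAT(0) spaces under a stability condition, and extend the Gromov-Schoen theory to them. It follows that non-elementary actions on $\R$-trees of the fundamental group of a compact astheno-K\"ahler manifold come from holomorphic maps to curves.
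\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\geq 2$ with a Hermitian metric $\omega$. A smooth map $u$ from $X$ to a Riemannian manifold is called Hermitian harmonic if
$$\Lambda_\omega\,\bp^{\nabla}\partial u=0,$$
where $\nabla$ is the Levi-Civita connection of the target. The metric $\omega$ is called astheno-K\"ahler if $\partial\bp\omega^{n-2}=0$. Both notions are due to Jost and Yau (\cite{JY}), who used them to carry Siu's rigidity method beyond K\"ahler geometry. K\"ahler manifolds, compact complex surfaces and pluriclosed threefolds are all astheno-K\"ahler.

If $\omega$ is K\"ahler, Hermitian harmonic maps are the critical points of the energy, and the energy makes sense for singular targets. Gromov and Schoen (\cite{GS}) and Korevaar and Schoen (\cite{KS1,KS2}) built on this a theory of harmonic maps into CAT(0) spaces. Its regularity theorem now covers all $\R$-trees (\cite{Sun}) and all Euclidean buildings (\cite{BDM}). A main application is that non-elementary actions of K\"ahler groups on trees come from fibrations over curves (\cite{GS,Sim,Sun}). This includes the theorems that a K\"ahler group is not a free product and does not have infinitely many ends (\cite{Gr,ABR}).

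For general $\omega$ the equation is not the Euler-Lagrange equation of an energy on $X$. Existence has been studied for smooth targets (\cite{JY,Ni,CJW}), and L\"ubke (\cite{Lu}) related it to a stability condition for flat vector bundles. Carlson and Toledo (\cite{CT}) applied the smooth theory to surfaces of class VII. For singular targets, Sturm's semigroup method (\cite{St}) allows non-symmetric operators and gives Lipschitz solutions of the Dirichlet problem. It does not supply the minimizing property on which the Gromov-Schoen regularity theory rests. To our knowledge it has been open whether the theories of Jost-Yau and Gromov-Schoen have a common extension, and whether the above theorems on K\"ahler groups hold for astheno-K\"ahler manifolds. We answer both questions affirmatively.

The analysis is done in a more general setting. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\geq2$, let $V$ be a smooth vector field, and put $L=\Delta+V$. The Hermitian case is $L=2\sqrt{-1}\Lambda_\omega\partial\bp$. We equip $M\times\R$ with the metric and the measure
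\begin{equation}\label{lift}
\hat g=g+(dt-V^\flat)^2,\qquad d\nu=e^t\,d\mathrm{vol}_g\,dt,
\end{equation}
where $V^\flat$ is the $1$-form dual to $V$. Let $(Y,d)$ be a complete CAT(0) space.

\begin{defn}\label{def1}
A map $u$ from an open subset $U$ of $M$, or of its universal cover $\wM$, to $Y$ is $V$-harmonic if the map $\hat u(x,t)=u(x)$ locally minimizes $\int|\nabla\hat u|^2_{\hat g}\,d\nu$ on $U\times\R$. When $L=2\sqrt{-1}\Lambda_\omega\partial\bp$, we call $u$ Hermitian harmonic.
\end{defn}

For smooth targets this is the usual equation $\tau(u)+du(V)=0$, see Lemma \ref{oper}. Thus the equation becomes variational in one more dimension. The difficulty moves to the existence problem, since $M\times\R$ is non-compact, has infinite measure, and the solution must not depend on $t$.

Let $\Gamma=\pi_1(M)$ act isometrically on $Y$. There is a unique smooth positive probability measure $\mu$ on $M$ with $\int_MLf\,d\mu=0$ for all smooth $f$; in the Hermitian case its density is given by the Gauduchon factor (\cite{Ga}). For a homomorphism $\chi:\Gamma\to\R$, choose a smooth function $h$ on $\wM$ with $h(\gamma x)=h(x)+\chi(\gamma)$, and set
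$$\deg\chi=\int_MLh\,d\mu .$$
This does not depend on $h$. Fix $y_0\in Y$. Consider sequences $y_k\in Y$ with
\begin{equation}\label{seq}
R_k:=d(y_k,y_0)\to\infty,\qquad d(\gamma y_k,y_k)=o(R_k)\quad\text{for every }\gamma\in\Gamma .
\end{equation}
Along a subsequence, the limit
$$\chi(\gamma)=\lim_{k\to\infty}\big(d(\gamma y_0,y_k)-d(y_0,y_k)\big)$$
exists for every $\gamma$, and it is a homomorphism (Lemma \ref{char}). We call it an asymptotic character. The action is called $V$-stable (semi-stable) if
$$\deg\chi>0\ \ (\geq0)\quad\text{for every asymptotic character }\chi .$$

\begin{thm}\label{theorem1}
Let $\Gamma=\pi_1(M)$ act isometrically on a complete CAT(0) space $Y$.
\begin{enumerate}
\item If the action is $V$-stable, there is an equivariant $V$-harmonic map $u:\wM\to Y$. It is locally Lipschitz, and any two such maps are at constant distance.
\item If there is an equivariant $V$-harmonic map, the action is $V$-semi-stable.
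\end{enumerate}
\end{thm}

If $Y$ is locally compact, the asymptotic characters are the Busemann characters of the fixed points at infinity. If $Y$ is finite-dimensional and $\Gamma$ fixes no point of $Y\cup\partial Y$, there are no asymptotic characters, by \cite[Proposition 1.8]{CL}. In both cases, therefore, an action without fixed points at infinity has an equivariant $V$-harmonic map. For $V=0$ all degrees vanish, stability is the properness condition of \cite{KS2}, and we recover the existence theorem proved there. For $V\neq0$ a stable action may fix a point at infinity. An example is the action of the fundamental group of an Inoue surface on the upper half-plane.

\begin{thm}\label{theorem2}
Let $Y$ be a Euclidean building, not necessarily locally finite, and let $u:\wM\to Y$ be $V$-harmonic. Then there is a closed set $\Sigma$ of Hausdorff dimension at most $m-2$, outside which $u$ locally maps into an apartment. If $M=X$ is astheno-K\"ahler and $u$ is equivariant and Hermitian harmonic, then $u$ is pluriharmonic outside $\Sigma$.
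\end{thm}

An action on an $\R$-tree is minimal if there is no proper invariant subtree. A holomorphic surjection $F:X\to C$ with connected fibres onto a compact Riemann surface gives $C$ an orbifold structure, defined by the multiple fibres.

\begin{thm}\label{theorem3}
Let $X$ be a compact astheno-K\"ahler manifold, and let $\Gamma=\pi_1(X)$ act minimally on an $\R$-tree $T$ which is neither a point nor a line.
\begin{enumerate}
\item If no end of $T$ is fixed, there is a holomorphic surjection $F:X\to C$ with connected fibres onto a hyperbolic orbifold curve such that the action factors through $F_*:\Gamma\to\pi_1^{\rm orb}(C)$.
\item If an end is fixed, its Busemann character has degree at most $0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Let $X$ be a compact astheno-K\"ahler manifold.
\begin{enumerate}
\item $\pi_1(X)$ has at most two ends and is not a non-trivial free product.
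\item If $X$ has no holomorphic map onto a curve and $b_1(X)>0$, then $\pi_1(X)$ is an ascending HNN extension of a finitely generated group.
\end{enumerate}
\end{cor}

Hopf surfaces show that two ends can occur. Part (2) applies to every surface of class VII without non-constant meromorphic functions. Some hypothesis on $X$ is necessary, because every finitely presented group is the fundamental group of a compact complex threefold (\cite{Ta}). We do not decide the existence problem for strictly semi-stable actions, and we do not classify the actions in Theorem \ref{theorem3} (2).

To prove Theorem \ref{theorem1}, we add a term $\ve\Phi$ to the energy, where $\Phi$ behaves like the squared distance to a reference map. We solve the perturbed problem by exhaustion and the maximum principle, and then let $\ve\to0$ with the help of an integral inequality. For Hermitian-Einstein metrics this perturbation is due to Uhlenbeck and Yau (\cite{UY}), and it was combined with exhaustion and an integral identity in \cite{ZZZ}. In our setting the perturbation also forces the solution to be independent of $t$. Convergence without compactness of the target comes from Browder's argument for resolvents (\cite{Br}). An exponential weight in an auxiliary variable also appears in the elliptic regularization of the harmonic map flow (\cite{LSSW}). Finally, the Albanese map used in \cite{Sim} is not available for Theorem \ref{theorem3}, and we replace it by a local argument valid on any compact complex manifold.

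The paper is arranged as follows. Section 2 collects the facts we need about CAT(0) spaces and the lift (\ref{lift}). Section 3 solves the perturbed problem. Section 4 justifies integration by parts for maps into buildings, and Section 5 studies pluriharmonic maps to trees. The theorems are proved in Section 6.

\section{Preliminary results}

We write $(1-s)p+sq$ for the point at fraction $s$ of the geodesic from $p$ to $q$ in $Y$. We have
\begin{equation}\label{conv}
d^2((1-s)p+sq,y)\leq(1-s)d^2(p,y)+s\,d^2(q,y)-s(1-s)d^2(p,q)
\end{equation}
and, by quadrilateral comparison (\cite[\S2.1]{KS1}),
\begin{equation}\label{quad}
|d^2(p,y)-d^2(p,y')-d^2(p',y)+d^2(p',y')|\leq2\,d(p,p')\,d(y,y').
\end{equation}

The energy $E(u)=\int|\nabla u|^2_{\hat g}\,d\nu$ is the ordinary energy for the metric $e^{2t/(m-1)}\hat g$. So the results of \cite{KS1} apply to it, and we call its local minimizers harmonic. The energy is convex along geodesic homotopies and lower semi-continuous for $L^2$ convergence. Boundary values are preserved under $L^2$ limits with bounded energy. The Dirichlet problem is solvable, and harmonic maps are locally Lipschitz. There is an equivariant Lipschitz map $u_0:\wM\to Y$. We also use the Poincar\'e inequality (\cite[Chapter 9]{EF}): on a compact connected smooth domain $\Omega$,
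\begin{equation}\label{poin}
\inf_{y\in Y}\int_\Omega d^2(u,y)\leq C_\Omega\int_\Omega|\nabla u|^2 .
\end{equation}

Define the operator $\hL$ on $M\times\R$ by $\int\zeta\,\hL f\,d\nu=-\int\langle\nabla\zeta,\nabla f\rangle_{\hat g}\,d\nu$ for all test functions $\zeta$. It is elliptic, has no term of order zero, and its coefficients do not depend on $t$. Translation in $t$ preserves $\hat g$ and multiplies $\nu$ by a constant.

\begin{lem}\label{oper}
If $f$ does not depend on $t$, then $|\nabla f|_{\hat g}=|\nabla f|_g$ and $\hL f=Lf$. A smooth map into a Hadamard manifold is $V$-harmonic if and only if $\tau(u)+du(V)=0$.
\end{lem}

\begin{proof}
For any function $f$ we have $|df|^2_{\hat g}=|d_Mf+f_tV^\flat|_g^2+f_t^2$. If $f_t=0$, integration by parts gives
$$\int\langle\nabla\zeta,\nabla f\rangle_{\hat g}\,d\nu=\int\big(\langle d_M\zeta,d_Mf\rangle_g+\zeta_t\,Vf\big)\,d\nu=-\int\zeta\,(\Delta f+Vf)\,d\nu .$$
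The same computation with the pull-back connection gives the first variation at $\hat u$. By convexity, critical points are minimizers.
\end{proof}

\begin{lem}\label{vari}
Let $u,v$ be $W^{1,2}$ maps to $Y$ on a bounded domain in $\wM\times\R$, and let $\zeta\geq0$ be a test function. For small $s>0$ put $u_s=(1-s\zeta)u+s\zeta v$ and $v_s=(1-s\zeta)v+s\zeta u$. Then
\begin{equation}\label{var1}
E(u_s)+E(v_s)\leq E(u)+E(v)-s\int\langle\nabla\zeta,\nabla d^2(u,v)\rangle\,d\nu+O(s^2).
\end{equation}
If $v$ is a constant $y$, then
\begin{equation}\label{var2}
E(u_s)\leq E(u)-s\int\big(2\zeta|\nabla u|^2+\langle\nabla\zeta,\nabla d^2(u,y)\rangle\big)\,d\nu+O(s^2).
\end{equation}
\end{lem}

\begin{proof}
The first inequality is \cite[Lemma 2.4.2]{KS1}. The second is the computation of \cite[Proposition 2.2]{GS}, which holds in any CAT(0) space. Indeed, for $p'=ap+(1-a)y$ and $q'=bq+(1-b)y$, triangle comparison gives
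$$d^2(p',q')\leq ab\,d^2(p,q)+(a-b)\big(a\,d^2(p,y)-b\,d^2(q,y)\big).$$
Passing to energy densities, we obtain
$$|\nabla u_s|^2\leq(1-s\zeta)^2|\nabla u|^2-s\big\langle\nabla\zeta,\nabla\big((1-s\zeta)d^2(u,y)\big)\big\rangle,$$
and (\ref{var2}) follows.
\end{proof}

Let $L^*$ be the adjoint of $L$ in $L^2(\mu)$. We can write $L=\Delta_\mu+W$, where $\Delta_\mu=\mathrm{div}_\mu\nabla$ and $W$ is a vector field. The defining property of $\mu$ says that $\mathrm{div}_\mu W=0$. Hence $L^*=\Delta_\mu-W$ and $L^*1=0$.

We fix a relatively compact fundamental domain $\mathcal F\subset\wM$ and a function $0\leq\eta\in C_c^\infty(\wM)$ whose translates $\eta_\gamma=\eta\circ\gamma^{-1}$ have sum $1$. For a homomorphism $\chi$ we may take $h=\sum_\gamma\chi(\gamma)\eta_\gamma$ in the definition of the degree. Since $\nabla h$ descends to $M$, the integral of $\Delta_\mu h$ over $M$ vanishes. Therefore
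\begin{equation}\label{degree}
\int_{\mathcal F}\sum_\gamma\chi(\gamma)\,L^*\eta_\gamma\,d\mu=-\deg\chi,\qquad\sum_\gamma L^*\eta_\gamma=0 .
\end{equation}

For a point $\xi\in\partial Y$ fixed by $\Gamma$, let $b_\xi$ be a Busemann function decreasing towards $\xi$. The Busemann character is $\chi_\xi(\gamma)=b_\xi(\gamma y_0)-b_\xi(y_0)$.

\begin{lem}\label{char}
Let $\chi$ be the asymptotic character of a sequence $y_k$. Then
\begin{equation}\label{char1}
\frac{d^2(\gamma p,y_k)-d^2(p,y_k)}{2R_k}\to\chi(\gamma)
\end{equation}
uniformly for $p$ in bounded sets, and $\chi$ is a homomorphism. Suppose that $Y$ is locally compact, or that $Y$ is an $\R$-tree on which some element of $\Gamma$ is hyperbolic. Then the asymptotic characters are exactly the $\chi_\xi$ with $\xi\in\partial Y$ fixed.
\end{lem}

\begin{proof}
For $p=y_0$, (\ref{char1}) is the definition. Write $d(\gamma p,y_k)=d(p,\gamma^{-1}y_k)$. By (\ref{quad}), replacing $y_0$ by $p$ changes the numerator by at most $2d(p,y_0)\,d(\gamma^{-1}y_k,y_k)=o(R_k)$. This proves (\ref{char1}), and taking $p=\gamma'y_0$ gives additivity.

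If $\xi$ is fixed, points tending to infinity along a ray to $\xi$ satisfy (\ref{seq}) and give $\chi_\xi$. Conversely, let $y_k$ satisfy (\ref{seq}). In the locally compact case a subsequence converges to some $\xi\in\partial Y$. In a tree, a hyperbolic element moves $y$ by its translation length plus twice the distance from $y$ to its axis. So $y_k$ is at distance $o(R_k)$ from this axis, and a subsequence converges to one of its ends $\xi$. In both cases (\ref{seq}) shows that $\gamma y_k\to\xi$ as well. Hence $\xi$ is fixed and $\chi=\chi_\xi$.
\end{proof}

\section{The perturbed problem on the cylinder}

For $x\in\wM$ and $y\in Y$ put
$$\Phi_x(y)=\sum_\gamma\eta_\gamma(x)\,d^2(y,\gamma y_0).$$
Then $\Phi_{\gamma x}(\gamma y)=\Phi_x(y)$, and $\Phi_x$ satisfies (\ref{conv}) in place of $d^2(\cdot,y)$. For a map $u$ we write $\Phi(u)$ for the function $(x,t)\mapsto\Phi_x(u(x,t))$. For $0\leq\ve\leq1$, an $\ve$-minimizer is a map on an open subset of $\wM\times\R$ which locally minimizes
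$$E_\ve(u)=\int\big(|\nabla u|^2+\ve\,\Phi(u)\big)\,d\nu .$$
Differential inequalities are understood in the sense of distributions. The letter $C$ denotes constants independent of $\ve$ and of the maps.

\begin{lem}\label{ineq}
Let $u$ be an $\ve$-minimizer, $v$ a $\delta$-minimizer, and $y\in Y$. Then
\begin{align}
\hL\,d^2(u,v)&\geq(\ve+\delta)\,d^2(u,v)+(\ve-\delta)\big(\Phi(u)-\Phi(v)\big),\label{A}\\
\hL\,d^2(u,y)&\geq2|\nabla u|^2+\ve\big(d^2(u,y)+\Phi(u)-\Phi(y)\big),\label{B}\\
\hL\,\Phi(u)&\geq|\nabla u|^2+2\ve\,\Phi(u)-C\big(1+\sqrt{\Phi(u)}\big).\label{Cc}
\end{align}
\end{lem}

\begin{proof}
Take $\zeta$ with small support in Lemma \ref{vari}. By (\ref{conv}),
$$\Phi(u_s)\leq\Phi(u)+s\zeta\big(\Phi(v)-\Phi(u)-d^2(u,v)\big)+s^2\zeta^2d^2(u,v),$$
and similarly for $v_s$. Add the inequalities $E_\ve(u_s)\geq E_\ve(u)$ and $E_\delta(v_s)\geq E_\delta(v)$, use (\ref{var1}), divide by $s$ and let $s\to0$. This gives (\ref{A}). In the same way (\ref{var2}) gives (\ref{B}).

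Put $f_\gamma=d^2(u,\gamma y_0)$. Near a given point choose $\gamma_0$ with $\eta_{\gamma_0}>0$. Since $\sum_\gamma\eta_\gamma=1$,
$$\hL\,\Phi(u)=\sum_\gamma\eta_\gamma\hL f_\gamma+2\sum_\gamma\langle\nabla\eta_\gamma,\nabla(f_\gamma-f_{\gamma_0})\rangle+\sum_\gamma(f_\gamma-f_{\gamma_0})L\eta_\gamma .$$
The number of non-zero terms is uniformly bounded, and so is $d(\gamma y_0,\gamma_0y_0)$ in these terms. Hence $|f_\gamma-f_{\gamma_0}|\leq C(1+\sqrt{\Phi(u)})$. By (\ref{quad}) we also have $|\nabla(f_\gamma-f_{\gamma_0})|\leq C|\nabla u|$. By (\ref{B}), the first sum is at least $2|\nabla u|^2+2\ve\Phi(u)-C$. Absorbing $C|\nabla u|$ into $|\nabla u|^2+C$ gives (\ref{Cc}).
\end{proof}

We will apply the weak maximum principle to subsolutions of class $W^{1,1}$. It holds in this class, as one sees by testing with smooth non-negative solutions of the linear Dirichlet problem.

\begin{prop}\label{sol}
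For each $0<\ve\leq1$ there is an equivariant map $u_\ve:\wM\to Y$ of class $W^{1,2}_{\rm loc}$, with $\Phi(u_\ve)\leq C\ve^{-2}$, such that:
\begin{enumerate}
\item $\hat u_\ve$ satisfies (\ref{B}) and (\ref{Cc});
\item (\ref{A}) holds for $u=\hat u_\ve$ and $v=\hat u_\delta$;
\item (\ref{A}) holds with $\delta=0$ for $u=\hat u_\ve$ and any harmonic map $v$ on an open subset of $\wM\times\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider equivariant maps on $\wM\times(-R,R)$ with boundary values $u_0$, and integrate $E_\ve$ over $M\times(-R,R)$. Let $u,v$ be two such maps and $w$ their pointwise midpoint. Convexity gives
$$E_\ve(w)\leq\tfrac12E_\ve(u)+\tfrac12E_\ve(v)-\tfrac\ve4\int d^2(u,v)\,d\nu .$$
So a minimizing sequence is Cauchy in $L^2$, and it converges to a minimizer $u^R$. Variations supported in a small ball extend equivariantly, so $u^R$ is an $\ve$-minimizer.

By (\ref{Cc}), $\hL\Phi(u^R)\geq\ve\Phi(u^R)-C/\ve$. On the boundary we have $\Phi(u^R)=\Phi(u_0)\leq C$. The maximum principle yields
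\begin{equation}\label{c0}
\Phi(u^R)\leq C\ve^{-2}.
\end{equation}

Choose $\kappa=\kappa(\ve)>0$ so small that $\hL\cosh(\kappa t)\leq2\ve\cosh(\kappa t)$. Let $u,v$ be any two equivariant $\ve$-minimizers on $\wM\times(-R,R)$ satisfying (\ref{c0}). Then $d^2(u,v)\leq2\Phi(u)+2\Phi(v)\leq C\ve^{-2}$. By (\ref{A}) we have $\hL d^2(u,v)\geq2\ve\,d^2(u,v)$, and so
\begin{equation}\label{decay}
d^2(u,v)\leq C\ve^{-2}\,\frac{\cosh(\kappa t)}{\cosh(\kappa R)} .
\end{equation}
Applied to $u^R$ and $u^{R'}$ with $R'>R$, this shows that $u^R$ converges in $L^\infty_{\rm loc}$ as $R\to\infty$. Every translate of $u^R$ in $t$ is also an $\ve$-minimizer satisfying (\ref{c0}). Applying (\ref{decay}) to $u^R$ and such a translate, on their common domain, we see that the limit does not depend on $t$. We call it $\hat u_\ve$.

Testing (\ref{Cc}) with a cut-off function of $t$ and using (\ref{c0}), we bound the energy of $u^R$ on compact sets uniformly in $R$. Thus $u_\ve\in W^{1,2}_{\rm loc}$. The inequalities of Lemma \ref{ineq} pass to the limit by local uniform convergence and lower semi-continuity of the energy.
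\end{proof}

\section{Integration by parts across the singular set}

In this section $Y$ is a Euclidean building in the sense of \cite{KL}. A point is regular for a map to $Y$ if some neighbourhood of it is mapped into one apartment. We use three facts about a harmonic map $w$ from a Riemannian domain to $Y$. They involve the order of $w$ at a point near which it is not constant, which is a number $\geq1$ defined in \cite[Section 2]{GS}.

\medskip
{\bf (R1)} The set of non-regular points is closed and has Hausdorff codimension at least two (\cite[Theorem 1.1]{BDM}).

{\bf (R2)} A point of order one has a neighbourhood which is mapped into a convex subset isometric to $\R^k\times Y'$. Here $k\geq1$, and $Y'$ is a point or a Euclidean building of dimension $\dim Y-k$ (\cite[Section 6]{BDM}).

{\bf (R3)} At a point $p$ of order greater than one, the Lipschitz constant of $w$ on $B_r(p)$ tends to $0$ with $r$. This follows from the monotonicity formula and the interior Lipschitz estimate (\cite[Section 2]{GS}, \cite[Theorem 2.4.6]{KS1}).
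\medskip

For locally finite buildings (R1) and (R2) are due to \cite{GS}, and for $\R$-trees to \cite{Sun}.

Let $u$ be $V$-harmonic, with set of non-regular points $\Sigma$. The set of non-regular points of $\hat u$ is $\Sigma\times\R$. So (R1) gives
\begin{equation}\label{dim}
\dim_H\Sigma\leq m-2 .
\end{equation}
Outside $\Sigma$, the coordinates $u^a$ of $u$ in an apartment are smooth and satisfy $Lu^a=0$, by Lemma \ref{oper}.

By a quadratic identity we mean an identity
$$\mathrm{div}\,\Xi(f)=Q(f),$$
valid for all local real solutions of $Lf=0$, of the following form. The vector field $\Xi(f)$ is a sum of bilinear expressions in $(\nabla f,\nabla f)$ and $(\nabla f,\nabla^2f)$. The function $Q(f)$ is a quadratic form in $(\nabla f,\nabla^2f)$. All coefficients are smooth. Outside $\Sigma$ we put $\Xi(u)=\sum_a\Xi(u^a)$ and $Q(u)=\sum_aQ(u^a)$. These sums do not depend on the choice of Euclidean coordinates.

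\begin{prop}\label{parts}
If $u$ is a $V$-harmonic map to $Y$, then $|\nabla^2u|\in L^2_{\rm loc}$. For every quadratic identity, $\mathrm{div}\,\Xi(u)=Q(u)$ holds in the sense of distributions on the whole domain.
\end{prop}

\begin{proof}
We use induction on $\dim Y$, as in \cite[Theorem 6.4]{GS}. Call a point good if the conclusion holds in a neighbourhood of it, and let $B$ be the closed set of the other points. Regular points are good, so $B$ has measure zero.

Suppose that $\hat u$ has order one at $(x,0)$. By (R2), near $x$ we have $u=(u',u'')$ with values in $\R^k\times Y'$. Both components are $V$-harmonic, and $\Xi(u)$, $Q(u)$, $|\nabla^2u|^2$ are almost everywhere the sums of their contributions. The map $u'$ is smooth, and the induction hypothesis applies to $u''$. Thus $x$ is good. By (R3), the function $e=|\nabla u|^2$ therefore tends to zero at each point of $B$.

The formula for $\mathrm{div}(|\nabla f|^2Z)$, with $Z$ a fixed vector field, is a quadratic identity. Hence $e\in W^{1,2}_{\rm loc}$ outside $B$, and $|\nabla e|\leq2\sqrt e\,|\nabla^2u|$. Choose a smooth non-decreasing function $\varphi$ with $\varphi=0$ on $[0,1]$ and $\varphi=1$ on $[2,\infty)$, and put $\psi_\delta=\varphi(e/\delta)$. This function is bounded, lies in $W^{1,2}_{\rm loc}$, and vanishes near $B$. Outside $B$ we have $\Xi(u)\in L^2_{\rm loc}$ and $Q(u)\in L^1_{\rm loc}$. So, for any test function $\zeta$, we may test a quadratic identity with $\zeta\psi_\delta$.

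Bochner's formula is a quadratic identity with $\Xi(f)=\nabla|\nabla f|^2$ and
$$Q(f)=2|\nabla^2f|^2+2\mathrm{Ric}(\nabla f,\nabla f)-2\langle\nabla(Vf),\nabla f\rangle\geq|\nabla^2f|^2-C|\nabla f|^2 .$$
We test it with $\zeta^2\psi_\delta$ and drop the term containing $\varphi'|\nabla e|^2$, which has the favourable sign. Since $e$ is locally bounded, we get
$$\int\zeta^2\psi_\delta|\nabla^2u|^2\leq C'+C'\int|\zeta|\,\psi_\delta|\nabla^2u|,$$
with $C'$ independent of $\delta$. All these integrals are finite, so the left side is bounded uniformly in $\delta$. On the set $\{e=0\}$ we have $\nabla^2u=0$ almost everywhere. Letting $\delta\to0$ gives $|\nabla^2u|\in L^2_{\rm loc}$.

Now test an arbitrary quadratic identity with $\zeta\psi_\delta$. The term containing $\nabla\psi_\delta$ is at most
$$C'\int_{\{\delta<e<2\delta\}\cap\,\mathrm{supp}\,\zeta}\big(e+\sqrt e\,|\nabla^2u|\big)\frac{\sqrt e\,|\nabla^2u|}{\delta}\leq C''\int_{\{\delta<e<2\delta\}\cap\,\mathrm{supp}\,\zeta}\big(\delta+|\nabla^2u|^2\big).$$
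This tends to zero. The other terms converge by dominated convergence, because $\Xi(u)$ and $Q(u)$ vanish almost everywhere on $\{e=0\}$.
\end{proof}

\section{Pluriharmonic maps to trees}

In this section $X$ is any compact connected complex manifold of dimension $n\geq2$. No condition on a metric is needed.

\begin{prop}\label{lef}
Let $\pi_1(X)$ act on an $\R$-tree $T$, and let $u:\wX\to T$ be a non-constant equivariant locally Lipschitz map. Let $\Sigma\subset\wX$ be a closed invariant set with $\mathcal H^{2n-1}(\Sigma)=0$. Suppose that, locally outside $\Sigma$, we have $u=c\circ f$ with $f$ pluriharmonic and $c$ an isometric embedding of an interval. Then one of the following holds:
\begin{enumerate}
\item $u(\wX)$ is a line;
\item there is a holomorphic surjection $F:X\to C$ with connected fibres onto a compact Riemann surface, such that $u$ is locally constant on the preimage in $\wX$ of a general fibre.
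\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1. Reduction to a closed one-form.}
The symmetric differential $q=4(\partial f)^2$ is well defined, holomorphic and locally bounded outside $\Sigma$. It extends across $\Sigma$ (\cite{Sh}) and descends to $X$. It is not identically zero, since $u$ is not constant. Let $Z\subset X$ be its zero set. By continuity, locally outside $Z$ we have $q=(dg)^2$ for a holomorphic submersion $g$. So $q$ defines a singular holomorphic foliation of codimension one on $X$.

We claim that locally over $X\setminus Z$,
\begin{equation}\label{loc}
u=c\circ\mathrm{Re}\,g\quad\text{with $c$ an isometric embedding of an interval.}
\end{equation}
Take a coordinate box in which $\mathrm{Re}\,g$ is one of the real coordinates. Almost every segment parallel to one of the other coordinate axes misses $\Sigma$, and $u$ is constant on such segments. Hence $u=c\circ\mathrm{Re}\,g$ for some $c$. No level set of $\mathrm{Re}\,g$ is contained in $\Sigma$, so $c$ is locally isometric. In a tree this proves the claim.

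Resolve the singularities of a component of the closure in $T^*X$ of the set of square roots of $q$ over $X\setminus Z$. We obtain a compact connected manifold $X'$, a surjection $\pi:X'\to X$ which is unramified over $X\setminus Z$, and a closed holomorphic $1$-form $\alpha$ with $\pi^*q=\alpha^2$. The zero set of $\alpha$ is $Z'=\pi^{-1}(Z)$.

A local primitive of $\alpha$ is locally constant on $Z'$. Hence each connected component $D$ of $Z'$ has a neighbourhood on which $\alpha=dg_D$ with $g_D|_D=0$. After further blow-ups over $Z'$, we may assume that $g_D$ is a monomial in suitable coordinates at each point of $D$.

\textit{Step 2. The case of compact leaves.}
Suppose that, for some $D$, the zero set of $g_D$ near $D$ is $D$ itself. Then the fibres of $g_D$ over small values are compact near $D$. So the foliation on $X$ has infinitely many compact invariant hypersurfaces. By the theorem of Jouanolou and Ghys (\cite{Gh}), a codimension-one foliation with this property on a compact connected complex manifold has a non-constant meromorphic first integral.

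Through a point of $X\setminus Z$ passes at most one irreducible invariant hypersurface. If such a hypersurface meets $Z$ without being contained in it, its strict transform meets some $D$. It then contains one of the finitely many components of $g_D^{-1}(0)$ that meet $D$. Thus every point of $X$ lies on only finitely many compact irreducible invariant hypersurfaces. The first integral therefore has no point of indeterminacy. Its Stein factorization is a map $F$ as in (2), by (\ref{loc}) and continuity.

\textit{Step 3. A local property in the remaining case.}
From now on we suppose that every $D$ meets a component of $g_D^{-1}(0)$ which is not contained in $D$. Such a component has multiplicity one, because $\alpha\neq0$ outside $Z'$.

Let $g$ now denote a primitive of $\alpha$ on the universal cover $\wX'$, and let $u'$ be the pull-back of $u$ to $\wX'$. By a leaf we mean a path component of a fibre of $g$. We claim:

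\medskip
$(*)$ Every point of $\wX'$ has a neighbourhood in which any two points with the same value of $g$ lie on the same leaf.
\medskip

This is clear where $\alpha\neq0$. Let $\widetilde D$ be a connected component of the preimage of some $D$, and normalize $g$ to vanish on it. At a point $y\in\widetilde D$, take a coordinate polydisc $P$ in which
$$g=H^{d},\qquad H=z_1^{m_1}\cdots z_l^{m_l},\qquad\gcd(m_1,\dots,m_l)=1 .$$
The function $H$ is open, and its fibres in $P$ are connected. By our assumption, $d=1$ at some point of $\widetilde D$, and $(*)$ holds there.

The set of points of $\widetilde D$ where $(*)$ holds is open. To see that it is closed, suppose that $(*)$ holds with a neighbourhood $U'\subset P$ at some $y'\in\widetilde D\cap P$. The set $H(U')$ contains a disc around $0$. So every point close enough to $y$ lies on the same fibre of $H$, and hence on the same leaf, as a point of $U'$. Thus $(*)$ holds at $y$. Since $\widetilde D$ is connected, the claim follows.

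We note two more facts. First, $u'$ is constant on each leaf. Indeed, it is constant on the non-zero fibres of $H$ by (\ref{loc}), and on the zero fibre by continuity. Second, each leaf contains a point where $\alpha\neq0$, by the assumption of this step.

\textit{Step 4. The fibres of $g$ are connected.}
Give $\wX'$ a metric pulled back from $X'$. By compactness of $X'$, there is $\delta>0$ such that every ball $B(x,\delta)$ has the property in $(*)$. Since $g$ is open, there is also $r>0$ such that $g(B(x,\delta/2))$ contains the disc $\Delta_x=\{w:|w-g(x)|<r\}$ for every $x$.

Let $\mathcal L$ be the set of leaves. For $w\in\Delta_x$, let $\sigma_x(w)\in\mathcal L$ be the leaf containing $B(x,\delta)\cap g^{-1}(w)$. If the distance from $x$ to $x'$ is less than $\delta/2$, then $\sigma_x=\sigma_{x'}$ on $\Delta_x\cap\Delta_{x'}$. Moving along a leaf, we see that $\sigma_x$ depends only on the leaf $\ell$ of $x$, so we write it as $\sigma_\ell$. If $\ell'=\sigma_\ell(w)$, then $\ell'$ meets $B(x,\delta/2)$. Hence $\sigma_{\ell'}=\sigma_\ell$ on their common domain.

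It follows that the maps $\sigma_\ell$ are the local sections of a covering $\mathcal L\to\C$, under which every disc of radius $r$ is evenly covered. The natural map $\wX'\to\mathcal L$ is continuous and onto, so $\mathcal L$ is connected. Hence $\mathcal L\to\C$ is a bijection.

We can therefore write $u'=\phi\circ g$ with $\phi:\C\to T$. Every fibre of $g$ contains a point where $\alpha\neq0$. By (\ref{loc}), near each point of $\C$ the map $\phi$ is the composition of $\mathrm{Re}$ with an isometric embedding. So $\phi=c\circ\mathrm{Re}$ for an isometric embedding $c:\R\to T$. The image of $\wX'$ in $\wX$ contains the dense preimage of $X\setminus Z$. Thus $u(\wX)=c(\R)$, which is (1).
\end{proof}

\section{Proof of the theorems}

{\bf Proof of Theorem \ref{theorem1}}

Suppose that the action is $V$-stable. Let $u_\ve$ be given by Proposition \ref{sol}, and put
$$I_\ve=\int_M\Phi(u_\ve)\,d\mu .$$
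By Lemma \ref{oper}, inequalities for $\hL$ between functions independent of $t$ are inequalities for $L$. Integrating (\ref{Cc}) against $\mu$, we obtain
\begin{equation}\label{key}
\int_M|\nabla u_\ve|^2d\mu\leq C\big(1+\sqrt{I_\ve}\big).
\end{equation}
The right side grows only like $\sqrt{I_\ve}$, and this is what the next step uses.

\medskip
$\bullet$ \textit{Step 1.} We show that $I_\ve$ is bounded.

Otherwise there are $\ve_k$ with $I_k:=I_{\ve_k}\to\infty$. Write $u_k=u_{\ve_k}$. Choose a compact connected smooth domain $\Omega\subset\wM$ containing $\mathcal F$ and its translates by a finite generating set of $\Gamma$. By (\ref{poin}) and (\ref{key}), there are points $y_k\in Y$ with
\begin{equation}\label{near}
\|d(u_k,y_k)\|_{L^2(\Omega)}\leq CI_k^{1/4}.
\end{equation}
With $R_k=d(y_k,y_0)$, this gives $I_k^{1/2}\leq C(1+R_k+I_k^{1/4})$. Hence $I_k^{1/2}\leq CR_k$ for large $k$, and $R_k\to\infty$. For a generator $\gamma$ and $x\in\mathcal F$, equivariance gives
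$$d(\gamma y_k,y_k)\leq d(y_k,u_k(x))+d(u_k(\gamma x),y_k).$$
Integrating over $\mathcal F$ and using (\ref{near}), we get $d(\gamma y_k,y_k)=O(R_k^{1/2})$. So (\ref{seq}) holds, and a subsequence defines an asymptotic character $\chi$.

We test (\ref{B}) for $y=y_0$ with $\eta\,d\mu$ and discard the non-negative terms. This gives
$$\int_{\wM}d^2(u_k,y_0)\,L^*\eta\,d\mu\geq-C .$$
Now write the integral as a sum over the translates of $\mathcal F$. By equivariance and the second identity in (\ref{degree}),
$$\int_{\mathcal F}\sum_\gamma\big(d^2(u_k,\gamma y_0)-d^2(u_k,y_0)\big)L^*\eta_\gamma\,d\mu\geq-C .$$
Only finitely many $\gamma$ occur. By (\ref{quad}) and (\ref{near}), replacing $u_k$ by $y_k$ changes the left side by $O(R_k^{1/2})$. We divide by $2R_k$ and let $k\to\infty$. Then (\ref{char1}) and (\ref{degree}) give $\deg\chi\leq0$, contrary to stability.

\medskip
$\bullet$ \textit{Step 2.} We show that $u_\ve$ converges to a $V$-harmonic map.

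Let $\delta<\ve$. Integrating (\ref{A}) for $u_\ve$ and $u_\delta$ against $\mu$, we get
$$(\ve+\delta)\int_Md^2(u_\ve,u_\delta)\,d\mu\leq(\ve-\delta)(I_\delta-I_\ve).$$
Thus $I_\ve$ is non-decreasing as $\ve$ decreases, and $\int_Md^2(u_\ve,u_\delta)\,d\mu\leq I_\delta-I_\ve$. By Step 1, $u_\ve$ is Cauchy in $L^2$ as $\ve\to0$. Its limit $u$ is equivariant, and it has locally finite energy by (\ref{key}).

Let $B\subset\wM\times\R$ be a small ball, and let $v$ be the harmonic map on $B$ with the boundary values of $\hat u$. By Proposition \ref{sol} (3), we have $\hL d^2(\hat u_\ve,v)\geq-\ve\Phi(v)$. In the limit, $d^2(\hat u,v)$ is a subsolution with zero boundary values. Hence $\hat u=v$ on $B$. So $u$ is $V$-harmonic, and in particular locally Lipschitz.

If $u'$ is another equivariant $V$-harmonic map, then $Ld^2(u,u')\geq0$ on $M$ by (\ref{A}). So $d(u,u')$ is constant. This proves (1).

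\medskip
$\bullet$ \textit{Step 3.} We prove (2).

Let $u$ be equivariant and $V$-harmonic, and let $\chi$ be the asymptotic character of a sequence $y_k$. We test (\ref{B}) for $\ve=0$ and $y=y_k$ with $\eta\,d\mu$. As in Step 1,
$$\int_{\mathcal F}\sum_\gamma\big(d^2(\gamma^{-1}u,y_k)-d^2(u,y_k)\big)L^*\eta_\gamma\,d\mu\geq0 .$$
After division by $2R_k$, the expression in parentheses tends uniformly on $\mathcal F$ to $-\chi(\gamma)$, by (\ref{char1}). Then (\ref{degree}) gives $\deg\chi\geq0$. \hfill$\Box$

\bigskip
{\bf Proof of Theorem \ref{theorem2}}

The first assertion is (\ref{dim}). For the second we use the identity of Jost and Yau. Let $f$ be a local real solution of $\Lambda_\omega\partial\bp f=0$, and put $\Theta=\sqrt{-1}\partial f\wedge\bp f$ and $\Omega=\omega^{n-2}/(n-2)!$. We have $\sqrt{-1}\partial\bp\Theta=-(\sqrt{-1}\partial\bp f)^2$, and the real form $\sqrt{-1}\partial\bp f$ is primitive. Using $\partial\bp\Omega=0$ and the Hodge-Riemann relation, we find
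$$\sqrt{-1}\,d\big(\bp\Theta\wedge\Omega+\Theta\wedge\partial\Omega\big)=\sqrt{-1}\,\partial\bp\Theta\wedge\Omega=|\partial\bp f|^2\,\frac{\omega^n}{n!}.$$
The real part of this equation is a quadratic identity. Since $u$ is equivariant, the corresponding $\Xi(u)$ and $Q(u)$ descend to $X$. By Proposition \ref{parts} we may test the identity with the function $1$. This gives $\int_X\sum_a|\partial\bp u^a|^2\omega^n=0$, so $\partial\bp u^a=0$ outside $\Sigma$. \hfill$\Box$

\bigskip
{\bf Proof of Theorem \ref{theorem3}}

The group $\Gamma$ is finitely generated and has no fixed point. So it contains a hyperbolic element, and by minimality $T$ is the union of the axes of such elements (\cite{CM}). Let $Y$ be obtained from the completion of $T$ by attaching two rays at every point. This is a complete $\R$-tree in which every segment extends to a line, and hence a Euclidean building of dimension one. The action extends to $Y$. A fixed end of $Y$ is an end of every axis, so it is an end of $T$. There is at most one, because $T$ is not a line.

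Suppose either that there is no fixed end, or that there is a fixed end $\xi$ with $\deg\chi_\xi>0$. By Lemma \ref{char} the action on $Y$ is stable. Theorems \ref{theorem1} and \ref{theorem2} give an equivariant map $u:\wX\to Y$ satisfying the hypotheses of Proposition \ref{lef}. It is not constant, since $\Gamma$ has no fixed point. Its image is not a line, since an invariant line would contain every axis. So we obtain a fibration $F:X\to C$ as in Proposition \ref{lef} (2).

Let $N\subset\Gamma$ be the image of the fundamental group of a general fibre. It is normal, and $\Gamma/N=\pi_1^{\rm orb}(C)$ (\cite[Lemma 4.2]{CKO}). The group $N$ preserves a connected component of the preimage of the fibre in $\wX$, and $u$ is constant on this component. So the fixed set of $N$ in $Y$ is a non-empty $\Gamma$-invariant subtree. It contains every axis, and hence $N$ acts trivially on $T$.

If no end is fixed, then $\Gamma/N$ contains a non-abelian free group (\cite{CM}). The orbifold $C$ is therefore hyperbolic, and (1) is proved.

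If $\xi$ is fixed and $\deg\chi_\xi>0$, then $\chi_\xi$ vanishes on $N$. So it is the period homomorphism of $F^*\beta$ for a real harmonic $1$-form $\beta$ on $C$. A primitive of $F^*\beta$ on $\wX$ is pluriharmonic, and it is therefore annihilated by $L$. Hence $\deg\chi_\xi=0$. This contradiction proves (2). \hfill$\Box$

\bigskip
{\bf Proof of Corollary \ref{cor1}}

Suppose that $\Gamma=\pi_1(X)$ has infinitely many ends. By Stallings' theorem it acts minimally on a simplicial tree with finite edge stabilizers and without a fixed point. This tree is not a line and has no fixed end, since otherwise $\Gamma$ would be virtually cyclic. By Theorem \ref{theorem3}, the kernel of $\Gamma\to\pi_1^{\rm orb}(C)$ acts trivially, so it is finite. But a cocompact Fuchsian group has one end, a contradiction.

The only non-trivial free product with finitely many ends is $\Z/2*\Z/2$. This group acts on $\R$ with a hyperbolic element and no fixed end. If it were $\Gamma$, Theorems \ref{theorem1} and \ref{theorem2} would give a non-constant equivariant pluriharmonic function $u$ on $\wX$. Then $\partial u$ would descend to a non-zero closed holomorphic $1$-form on a double cover of $X$ with fundamental group $\Z$. Its real and imaginary parts are independent in real cohomology, because pluriharmonic functions on a compact connected manifold are constant. This is impossible when $b_1=1$, and (1) follows.

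If $b_1(X)>0$, then $\Gamma$ is finitely presented and maps onto $\Z$. By \cite[Theorem A]{BS}, it is an HNN extension of a finitely generated group. If this extension is not ascending, its Bass-Serre tree is minimal, is not a line, and has no fixed end. Theorem \ref{theorem3} then gives a holomorphic map from $X$ onto a curve. This proves (2). \hfill$\Box$

\end{document}
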